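# Information Relaxation and a Polynomial-Time Approximation Scheme for Dual-Sourcing Inventory Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a polynomial-time approximation scheme for the periodic-review dual-sourcing inventory problem with i.i.d. demand and long-run average cost. For each fixed $\varepsilon>0$, a deterministic algorithm finds a policy whose cost is at most $1+\varepsilon$ times the optimum, in time polynomial in the lead times and the size of the data. The degree of the polynomial is $O(\varepsilon^{-2})$, whatever the costs and the demand distribution. The result covers the lost-sales problem with a lead time, for which the best general guarantee we know of was a factor of 2. The proof treats the problem as an information relaxation of one in which slow orders are committed in blocks. A pathwise dual bound and an average over randomly paused copies of the system show that the gap of this relaxation is small. As a result, $O(\varepsilon^{-2})$ numbers suffice to describe the pipeline. We solve the reduced problem exactly by computing its best subsolution.

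## 1 Introduction

Many firms replenish a product from two sources: a cheap supplier with a long lead time and an expensive one with a short lead time. The resulting dual-sourcing problem is among the oldest in inventory theory. When the lead times differ by one period, a base-stock policy is optimal (Fukuda 1964). When they differ by $L>1$ periods, optimal decisions depend on the individual orders in transit (Whittemore and Saunders 1977), and the Bellman equation has an $L$-dimensional state. The lost-sales problem of Karlin and Scarf (1958) has the same difficulty and is in fact a special case (Sheopuri et al. 2010). Exact solution is thus limited to short lead times, which raises two questions:

1. How much must a nearly optimal policy remember about the pipeline?
2. Can such a policy be found in time polynomial in the lead time?

We answer both with information relaxation. Brown et al. (2010) developed this technique to assess a given policy. Chen, Ma, Liu and Yu (2020) made it constructive. They build a penalty from the current solution, solve the relaxed problem path by path, and average. This yields a subsolution of the Bellman equation, from which they read off a new policy. Our argument, which turns an optimal policy into a simple one, also involves a penalty, an average and a subsolution, but our averaging acts on policies and is applied only once. They test their method numerically on lost-sales instances, but consider neither dual sourcing nor polynomial-time guarantees.

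Our first contribution is structural. Divide time into blocks of about $\varepsilon^2L$ periods. Require the regular deliveries in each block to consist of a constant rate and one lump, both chosen in advance. We prove that this restriction raises the optimal cost by a factor of only $1+O(\varepsilon)$, with an absolute constant. Three observations drive the proof.

- A martingale penalty built from a policy's own orders shows that a cheap policy cannot have strongly fluctuating cumulative deliveries.
- Seeing $j$ more demands before placing each regular order is worth a factor of at most $1+j/L$. To show this, we run the better-informed policy on a clock that pauses at random and average over the clock. The averaging also smooths the deliveries.
- What variation remains within a block can be removed by expediting or by shifting deliveries. The cheaper of the two is always cheap enough.

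Our second contribution is an algorithm. A lossless rounding reduces the block schedules to a catalogue of polynomial size, and one linear program then gives a $(1+\varepsilon)$-optimal policy. To our knowledge, this is the first polynomial-time approximation scheme for either dual sourcing or lost sales when the lead time is part of the input.

Earlier work on dual sourcing has concentrated on structured heuristics. These include the dual-index (Veeraraghavan and Scheller-Wolf 2008), tailored base-surge (Allon and Van Mieghem 2010) and capped dual-index (Sun and Van Mieghem 2019) policies. Among worst-case results, Levi et al. (2008) prove a factor of 2 for lost sales, and also allow nonstationary demand. Xin (2022) proves a factor of 1.79 for continuous-review models with Poisson demand. The scheme of Chen et al. (2014) reaches any accuracy, but is exponential in the lead time.

The closest results are asymptotic. Constant regular orders become optimal as $L\to\infty$, both for lost sales (Goldberg et al. 2016, Xin and Goldberg 2016) and for dual sourcing (Xin and Goldberg 2018). Base-stock policies become optimal as the lost-sales penalty grows (Huh et al. 2009). One can use a constant order above a threshold on $L$ and dynamic programming below it. The exponent of the running time then depends on the costs and on the demand law, and Section 3.4 shows that no threshold works for all demand laws. Our use of convexity and stationarity owes much to the Jensen arguments of Xin and Goldberg. Approximation schemes of a different kind exist for optimal stopping (Chen and Goldberg 2026) and, with additive error, for online packing (Cetin et al. 2025).

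Section 2 sets up the model. Section 3 proves the structural result and illustrates it. Section 4 gives the algorithm and its guarantee, and Section 5 applies them to lost sales. Longer proofs are in the appendices.

## 2 The Dual-Sourcing Problem and Its Information Structure

Demands $D_1,D_2,\dots$ are i.i.d. on $\{0,\dots,M\}$ with mean $\mu>0$. The express supplier has lead time $L_0\ge0$ and unit price $c>0$. The regular supplier has lead time $L_0+L$ with $L\ge1$, and its price is normalized to zero as usual. Unmet demand is backlogged. Holding and backlog cost $h>0$ and $b>0$ per unit per period.

We use the standard reduction to the expedited inventory position. Let $y_t$ be the net inventory plus all orders due within $L_0$ periods, measured after ordering in period $t$. Let $e_t$ be the express order of period $t$. Let $q_t$ be the regular order placed in period $t-L$, which we call the *delivery* of period $t$. Index the demands so that $D_t$ is the last one seen before ordering in period $t$. Then

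$$y_t=y_{t-1}+q_t+e_t-D_t. \tag{1}$$

The expected holding and backlog cost determined by $y_t$ is $G(y_t)$, where

$$G(y)=\mathbb E\big[h(y-S)^++b(S-y)^+\big] \tag{2}$$

and $S$ is a sum of $L_0+1$ independent demands. We also allow the case $L_0=0$, $S\equiv0$, $b=\infty$. There $G(y)=hy$ for $y\ge0$ and $G(y)=\infty$ otherwise, which models lost sales.

Let $\omega$ be a random seed independent of the demands. Put $\mathcal F_t=\sigma(\omega,D_1,\dots,D_t)$, with $\mathcal F_t=\sigma(\omega)$ for $t\le0$. A *policy* is a process $\pi=(q,e,y)$ that satisfies (1) with $q_t,e_t\ge0$, such that $e_t$ and $y_t$ are $\mathcal F_t$-measurable and $q_t$ is $\mathcal F_{t-L}$-measurable. Its cost is

$$C(\pi)=\liminf_{n\to\infty}\frac1n\sum_{t=1}^n\mathbb E\big[ce_t+G(y_t)\big].$$

We write $\mathrm{OPT}$ for the infimum of $C(\pi)$ over integer-valued policies with an *empty start*, meaning $y_0=q_1=\dots=q_L=0$. Fractional orders and other starts are used only in the analysis. By Lemma B.1, allowing fractional orders would not lower $\mathrm{OPT}$.

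Suppose we required $q_t$ to be $\mathcal F_{t-L-j}$-measurable. The problem above is then an information relaxation of this more constrained one, since it lets the manager see $j$ further demands before fixing each delivery. We will bound the gap of such relaxations.

Throughout, $m=\min(h,b)$, $\bar s=\mathbb ES$ and $S^*=(L_0+1)M$.

**Lemma 2.1.** *The function $G$ is convex, affine between consecutive integers where it is finite, nonincreasing on $(-\infty,0]$ and nondecreasing on $[S^*,\infty)$. Moreover:*

*(i) $G(y+d)\le G(y)+hd$ and $G(y-d)\le G(y)+bd$ for $d>0$;*

*(ii) $G(y)\ge m|y-\bar s|$, and $G(y)\ge b|y|$ for $y<0$;*

*(iii) $G(\bar s+\kappa z)\le\kappa\,G(\bar s+z)$ for $\kappa\ge1$ and all real $z$.*

## 3 A Duality-Driven Reduction of the Pipeline

In this section we start from an arbitrary policy in steady state and construct a simple policy of almost the same cost. Section 4 supplies a nearly optimal policy to start from.

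**Definition 3.1 (steady policy).** A bounded policy is *steady* if $\bar q=\mathbb Eq_t$ and $\bar e=\mathbb Ee_t$ do not depend on $t\ge1$, and if $\mathbb Ey_t$ and $H=\mathbb EG(y_t)<\infty$ do not depend on $t\ge0$.

A steady policy has cost $H+c\bar e$, and (1) gives $\bar q+\bar e=\mu$.

### 3.1 A Dual Bound on the Deliveries

Fix $a\ge0$ and $0\le n\le L$, and let all sums run over $t=a+1,\dots,a+n$. The quantity $\Gamma=\sum(q_t-\bar q)$ is $\mathcal F_a$-measurable. Hence the penalty

$$z=\operatorname{sign}(\Gamma)\sum(D_t-\mu)$$

has mean zero. Equation (1) and $\bar q+\bar e=\mu$ give

$$\Gamma=y_{a+n}-y_a+\sum(D_t-\mu)-\sum(e_t-\bar e).$$

Multiply by $\operatorname{sign}(\Gamma)$ and apply Lemma 2.1(ii). On every demand path,

$$\frac{G(y_a)+G(y_{a+n})}{m}+\sum e_t+z\ \ge\ |\Gamma|-n\bar e. \tag{3}$$

Inequality (3) holds even for express orders chosen with perfect foresight. It is a lower bound on the value of the penalized inner problem of the perfect information relaxation. Taking expectations proves the following.

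**Proposition 3.2.** *For every steady policy, $a\ge0$ and $0\le n\le L$,*

$$\mathbb E\Big|\sum_{t=a+1}^{a+n}(q_t-\bar q)\Big|\le\frac{2H}{m}+2n\bar e.$$

The penalty has removed the demand from the bound. This is why our estimates do not depend on the demand law.

### 3.2 Giving Up Foresight with a Random Clock

Let $P$ be a bounded random variable with positive integer values, and put

$$\kappa=1+\mathbb EP/L.$$

Consider a clock that runs for $L$ periods, pauses for an independent copy of $P$ periods, and repeats. We take its stationary version on $\mathbb Z$, independent of the demands and the seed. Let $I_t$ indicate that the clock runs in period $t$, so that $\mathbb EI_t=1/\kappa$. Let $v(t)=I_1+\dots+I_t$.

Given a steady policy $\pi$, we run a virtual copy $(\tilde q,\tilde e,\tilde y)$ of it on the demands of the running periods only. Its $v$-th demand is the real demand in the $v$-th running period. Write $\hat{\mathbb E}$ for expectation over the clock and the seed, with the real demands held fixed. We define $\mathcal T_P\pi=(q',e',y')$ by

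$$q'_t=\kappa\hat{\mathbb E}\big[I_t\tilde q_{v(t)}\big],\qquad e'_t=\kappa\hat{\mathbb E}\big[I_t\tilde e_{v(t)}\big],\qquad y'_t=\bar s+\kappa\hat{\mathbb E}\big[\tilde y_{v(t)}-\bar s\big]. \tag{4}$$

Each copy ignores some demands, but the scaled average serves every demand exactly once. A virtual lead time always contains exactly one pause, so each copy needs less information in real time than $\pi$ does.

**Theorem 3.3.** *If $\pi$ is steady, then $\mathcal T_P\pi$ is a policy with the following properties.*

*(i) If $P\ge j$ almost surely, then $q'_t$ is $\mathcal F_{t-L-j}$-measurable.*

*(ii) $\mathbb Ee'_t=\bar e$ and $\mathbb EG(y'_t)\le\kappa H$ for all $t\ge1$.*

*(iii) Let $P=\ell+U_1+U_2$, where $\ell\ge1$, the $U_i$ are independent and uniform on $\{0,\dots,w-1\}$, and $w\le L$. Then for $t>L+\ell+2w$,*

$$\mathbb E|q'_t-q'_{t-1}|\le\frac{4\kappa}{w^2}\Big(\frac Hm+w\bar e\Big).$$

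Parts (i) and (ii) bound the value of foresight. Part (iii), which rests on the dual bound, says that the new deliveries change slowly. Averaging over subsamples is also the classical way to show that sample means decrease in the convex order. Here it is applied to a whole controlled process.

### 3.3 Block Policies

For an integer $\ell\ge1$, *block* $j\ge0$ is the set of periods $\{j\ell+1,\dots,(j+1)\ell\}$.

**Definition 3.4 (block policy).** An *$\ell$-block policy* delivers $r_j\ge0$ in every period of block $j$, plus a lump $u_j\ge0$ in the first or the last period of that block. Both numbers are $\mathcal F_{j\ell+1-L}$-measurable. Express orders are unrestricted.

**Theorem 3.5.** *Let $k\ge2$ be an integer, $L\ge k^2$ and $\ell=\lfloor L/k^2\rfloor$. For every steady policy $\pi$ there is an $\ell$-block policy $\pi''$ with*

$$C(\pi'')\le(1+2/k)(1+4/k)\,C(\pi).$$

At most $2k^2+1$ blocks are in transit at any time. The pipeline is therefore described by $O(k^2)$ numbers, however large $L$ is. This answers our first question.

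### 3.4 An Illustration: Nearly Deterministic Demand

Take the lost-sales case with $\mathbb P(D=0)=\theta$ and $\mathbb P(D=1)=1-\theta$. The base-stock policy $q_t=D_{t-L}$, $y_t=\sum_{j=0}^{L-1}(1-D_{t-j})$ never runs out and costs $hL\theta$. For large $t$, formula (4) gives

$$q'_t=\sum_j\mathbb P(P=j)D_{t-L-j},\qquad y'_t=\sum_{j\ge0}\mathbb P(L+P>j)(1-D_{t-j}).$$

Deliveries become a moving average of past demand. The cost is exactly $\kappa hL\theta$, so Theorem 3.3(ii) is sharp.

Now consider the constant delivery $r=1-\theta-d$ with $d>0$. In steady state, $y_t-e_t=y_{t-1}+r-D_t$ and $y_te_t=0$. Squaring and taking expectations gives

$$2d\,\mathbb Ey_t=\theta(1-\theta)+d^2-\mathbb Ee_t^2.$$

Since $\mathbb Ee_t=d$ and $e_t\le\theta+d$, the cost is at least

$$cd+\frac{h\theta(1-\theta)}{2d}-\frac{h\theta}2\ \ge\ \sqrt{2ch\theta(1-\theta)}-\frac{h\theta}2.$$

For $d\le0$ the cost is infinite. For any fixed $L$, $c$ and $h$, the ratio of this bound to $hL\theta$ tends to infinity as $\theta\to0$. Thus no lead time is long enough to make constant orders nearly optimal for all demand laws.

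## 4 Implementation by a Finite Program

### 4.1 Subsolutions and the Algorithm

The rates in a block policy are real numbers. Placing them on a grid would cause an additive error, which is unacceptable because $\mathrm{OPT}$ can be exponentially small in the size of the data. We round cumulative orders instead, which produces schedules of the following form.

For integers $\ell,B\ge1$, the *catalogue* $\mathcal P(\ell,B)$ consists of all $p\in\{0,\dots,B\}^\ell$ for which some $\alpha\in[0,1)$ and $r\in[0,B]$ satisfy

$$p_i=\lfloor\alpha+ri\rfloor-\lfloor\alpha+r(i-1)\rfloor,\qquad 1<i<\ell. \tag{5}$$

The entries $p_1$ and $p_\ell$ are free. The catalogue has polynomial size (Lemma B.3).

Define a finite decision model $\mathcal M(\ell,B)$ as follows.

- The state $x$ in period $t$ consists of $t\bmod\ell$, the integer $y^-_t=y_{t-1}+q_t-D_t\in[-B-M,2B]$, and the schedules in $\mathcal P(\ell,B)$ of the blocks that meet $\{t+1,\dots,t+L-1\}$.
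- A feasible action $a$ chooses an integer $y_t\in[-B,B]$ with $y_t\ge y_t^-$ and $G(y_t)<\infty$. If a block starts in period $t+L$, the action also chooses that block's schedule from $\mathcal P(\ell,B)$.
- The cost is $g(x,a)=c(y_t-y_t^-)+G(y_t)$. The next state $x'$ is determined by $x$, $a$ and $D_{t+1}$.

Some states have no feasible action, which causes no difficulty. We call a policy *$(\ell,B)$-confined* if, from some deterministic period on, it generates $\mathcal F_t$-measurable feasible pairs $(x_t,a_t)$ of this model.

**Definition 4.1 (subsolution).** A number $\rho$ and a function $V$ on the states form a *subsolution* if, for every feasible pair $(x,a)$,

$$\rho+V(x)\le g(x,a)+\mathbb E[V(x')\mid x,a]. \tag{6}$$

This is the average-cost analogue of the subsolutions used by Chen et al. (2020). Maximizing $\rho$ subject to (6) is a linear program. Its dual, due to Manne (1960), minimizes $\sum\lambda(x,a)g(x,a)$ over probability vectors $\lambda$ on feasible pairs, subject to

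$$\sum_{a'}\lambda(x',a')=\sum_{x,a}\lambda(x,a)\,\mathbb P(x'\mid x,a)\quad\text{for every state }x'. \tag{7}$$

**Proposition 4.2.** *Suppose some $(\ell,B)$-confined policy has finite cost. Then both programs have optimal solutions, with a common value $\rho(\ell,B)$, and the following hold.*

*(i) Every $(\ell,B)$-confined policy costs at least $\rho(\ell,B)$.*

*(ii) The policy in Step 2 of Table I is deterministic and integer-valued. From an empty start, its average expected cost converges to $\rho(\ell,B)$.*

*(iii) If $\ell=1$, there is a steady policy of cost $\rho(1,B)$ with $|y_t|\le B$ and $q_t\le B$.*

> **Table I: A Block Approximation Scheme**
>
> **Step 0.** Initialization:
> - **Step 0a.** Set $k=\lceil14/\varepsilon\rceil$, $\ell=\max(1,\lfloor L/k^2\rfloor)$, $Y=6k(L_0+L)M$ and $B=5\ell Y$.
> - **Step 0b.** List $\mathcal P(\ell,B)$ and build $\mathcal M(\ell,B)$.
>
> **Step 1.** Compute an optimal subsolution $(\rho,V)$ and an optimal $\lambda$ in (7). Fix a pair $(x^\circ,a^\circ)$ with $\lambda(x^\circ,a^\circ)>0$.
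>
> **Step 2.** Output $\rho$ and the following policy. Let $\underline y=-B$ if $b<\infty$, and $\underline y=0$ otherwise.
> - **Step 2a.** Place no regular orders, and expedite only to keep $y_t\ge\underline y$, until $y_t=\underline y$.
> - **Step 2b.** Let $t_0$ be the first period at least $L$ periods later whose residue modulo $\ell$ is that of $x^\circ$. Schedule no deliveries up to $t_0$, and schedule after $t_0$ those committed in $(x^\circ,a^\circ)$. Hold $y_t=\underline y$ before $t_0$. In period $t_0$, expedite up to the level chosen by $a^\circ$.
> - **Step 2c.** From then on, in state $x$ take a fixed action $a$ with $\lambda(x,a)>0$.

### 4.2 Performance Analysis

The input consists of the lead times and the rational numbers $c$, $h$, $b$ and $\mathbb P(D=0),\dots,\mathbb P(D=M)$. Let $\beta$ be the total bit length of these rationals.

**Theorem 4.3.** *For every $\varepsilon\in(0,1]$, the algorithm in Table I outputs a policy of cost $\rho$ with*

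$$\mathrm{OPT}\le\rho\le(1+\varepsilon)\,\mathrm{OPT}.$$

*Its running time is at most*

$$\big(2(L_0+L)M/\varepsilon\big)^{O(\varepsilon^{-2})}\cdot\beta^{O(1)},$$

*where the implied constants are absolute.*

This answers our second question. The algorithm also encloses the unknown optimal cost in the interval $[\rho/(1+\varepsilon),\rho]$. The costs and the demand probabilities affect the running time only through their bit length.

The same tools bound the gap of the information relaxation described in Section 2. Write $\mathrm{OPT}(L)$ to show the dependence on $L$.

**Corollary 4.4.** *For every $j\ge1$, $\ \mathrm{OPT}(L)\le\mathrm{OPT}(L+j)\le(1+j/L)\,\mathrm{OPT}(L)$.*

## 5 Inventory Management with Lost Sales

Consider a single supplier with lead time $\tau\ge0$, holding cost $h$, and penalty $p$ per unit of lost demand. The stock at the end of period $t$ is

$$J_t=(J_{t-1}+q_t-D_t)^+,$$

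where the arrival $q_t$ may depend on $D_1,\dots,D_{t-\tau-1}$. We take $L=\tau+1$, $c=p$, $S\equiv0$ and $b=\infty$ in Section 2.

Every lost-sales policy is a policy of that model with the same cost, where $e_t$ is the lost demand. Conversely, take a finite-cost policy of the model with an empty start, and use its deliveries in the lost-sales system. Since $y_t\ge0$, induction gives $J_t\le y_t$. Cumulative lost demand equals

$$J_t+\sum_{s\le t}(D_s-q_s)\le y_t+\sum_{s\le t}(D_s-q_s)=\sum_{s\le t}e_s.$$

So neither cost component increases, and Theorem 4.3 applies.

**Corollary 5.1.** *For the average-cost lost-sales problem, a $(1+\varepsilon)$-optimal policy can be computed in time $\big(2(\tau+1)M/\varepsilon\big)^{O(\varepsilon^{-2})}\beta^{O(1)}$.*

## 6 Conclusions

For any fixed relative accuracy, long lead times do not make dual sourcing or lost sales intractable. A dual bound limits how much a good policy's deliveries can fluctuate, and a random clock converts that bound into a short description of the pipeline.

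The result is a complexity statement, and the exponent is too large for direct use. It assumes i.i.d. demand and the average-cost criterion, and the running time is polynomial in $M$ rather than in $\log M$. Whether the time can also be made polynomial in $1/\varepsilon$ remains open.

# Appendix

## A Proofs of the Results in Sections 2 and 3

*Proof of Lemma 2.1.* Let $\phi(u)=hu^++b(-u)^+$, so that $G(y)=\mathbb E\phi(y-S)$. The shape of $G$, part (i), and the second claim of (ii) follow from the shape of $\phi$ and from $S\in\{0,\dots,S^*\}$. Jensen's inequality gives $G(\bar s+z)\ge\phi(z)\ge m|z|$, which completes (ii).

For (iii), put $\xi=S-\bar s$ and note that $\kappa z-\xi=(z-\xi)+(\kappa-1)z$. Since $\phi$ is subadditive and positively homogeneous,

$$G(\bar s+\kappa z)\le G(\bar s+z)+(\kappa-1)\phi(z)\le\kappa\,G(\bar s+z).\qquad\square$$

*Proof of Theorem 3.3.* Realize the clock as a stationary Markov chain whose state records either the position within a run or the remaining length of a pause. Each of the $L$ running states has probability $1/(L+\mathbb EP)$, so $\mathbb EI_t=1/\kappa$. We use two facts.

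(a) Given the clock, the virtual demands are i.i.d. with the original law. Hence the virtual copy has the law of $\pi$.

(b) If $I_s=1$, the $L$-th running period after $s$ is $s+L+P_s$, where $P_s$ is the length of the first pause after $s$. By the Markov property, on $\{I_s=1\}$ the variable $P_s$ has the law of $P$ and is independent of $(I_u)_{u\le s}$.

The virtual copy satisfies

$$\tilde y_{v(t)}-\tilde y_{v(t-1)}=I_t\big(\tilde q_{v(t)}+\tilde e_{v(t)}-D_t\big).$$

Applying $\kappa\hat{\mathbb E}$ gives (1) for $(q',e',y')$. The new orders are nonnegative, and $e'_t$ and $y'_t$ depend only on $D_1,\dots,D_t$.

(i) Suppose $I_t=1$. The delivery $\tilde q_{v(t)}$ depends on the seed and the first $(v(t)-L)^+$ virtual demands. By (b), these demands occur no later than period $t-L-j$.

(ii) By (a), $\mathbb Ee'_t=\kappa\,\mathbb E[I_t]\,\bar e=\bar e$. By Lemma 2.1(iii) and Jensen's inequality,

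$$G(y'_t)\le\kappa\,G\big(\hat{\mathbb E}\tilde y_{v(t)}\big)\le\kappa\,\hat{\mathbb E}\,G(\tilde y_{v(t)}).$$

By (a), the right side has mean $\kappa H$.

(iii) For $s\ge1$, define the averaged order placed in period $s$ by

$$O_s=\kappa\hat{\mathbb E}\big[I_s\tilde q_{v(s)+L}\big].$$

If $t>L+\max P$, then (b) gives

$$I_t\tilde q_{v(t)}=\sum_{s\ge1}I_s\,\tilde q_{v(s)+L}\,\mathbf 1\{s+L+P_s=t\}.$$

With the demands and the seed fixed, $I_s\tilde q_{v(s)+L}$ is a function of $(I_u)_{u\le s}$. The independence in (b) therefore yields

$$q'_t=\sum_j\mathbb P(P=j)\,O_{t-L-j}=\frac1{w^2}\sum_{i=0}^{w-1}\sum_{i'=0}^{w-1}O_{t-L-\ell-i-i'}.$$

For $t>L+\ell+2w$ the formula applies to both $t$ and $t-1$, and the sum over $i'$ telescopes:

$$q'_t-q'_{t-1}=\frac1{w^2}\Big(\sum_{i=0}^{w-1}(O_{t-L-\ell-i}-\bar q)-\sum_{i=0}^{w-1}(O_{t-L-\ell-w-i}-\bar q)\Big). \tag{8}$$

Let $A$ be any set of $w$ consecutive positive integers. Since $\kappa\,\mathbb EI_s=1$,

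$$\sum_{s\in A}(O_s-\bar q)=\kappa\hat{\mathbb E}\Big[\sum_{s\in A}I_s\big(\tilde q_{v(s)+L}-\bar q\big)\Big].$$

Given the clock, the inner sum runs over at most $w\le L$ consecutive virtual deliveries. By (a) and Proposition 3.2, the left side has expected absolute value at most $\kappa(2H/m+2w\bar e)$. Applying this to both sums in (8) proves (iii). $\square$

*Proof of Theorem 3.5.* Put $w=k\ell\le L$ and take $P$ as in Theorem 3.3(iii). Then

$$\kappa\le1+(k+1)\ell/L\le1+2/k.$$

Let $(q',e',y')=\mathcal T_P\pi$. With the minimum and the sum taken over block $j$, define

$$r_j=\min_t q'_t,\qquad\Delta_j=\sum_t(q'_t-r_j).$$

Since $P\ge\ell$, Theorem 3.3(i) shows that all $q'_t$ in block $j$ are $\mathcal F_{j\ell-L}$-measurable. So are $r_j$ and $\Delta_j$.

The policy $\pi''$ delivers $r_j$ in each period of block $j$. It supplies the remainder $\Delta_j$ in one of three ways, according to the cost parameters.

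- If $c\le m\ell$, set $u_j=0$ and $e''_t=e'_t+q'_t-r_j$. Then $y''=y'$, and the extra cost of the block is $c\Delta_j$.
- If $c>m\ell$ and $h\le b$, keep $e''=e'$ and deliver $u_j=\Delta_j$ in the first period. Then $0\le y''_t-y'_t\le\Delta_j$ in the block.
- If $c>m\ell$ and $b<h$, keep $e''=e'$ and deliver $u_j=\Delta_j$ in the last period. Then $-\Delta_j\le y''_t-y'_t\le0$ in the block.

In every case, $y''=y'$ at the end of each block. By Lemma 2.1(i), the extra cost of block $j$ is at most $\min(c,m\ell)\Delta_j$.

Each term $q'_t-r_j$ is at most the total variation of $q'$ within the block. For all large $j$, Theorem 3.3(iii) therefore gives

$$\mathbb E\Delta_j\le\ell^2\cdot\frac{4\kappa}{w^2}\Big(\frac Hm+w\bar e\Big).$$

The extra expected cost per period is then at most

$$\min(c,m\ell)\,\frac{4\kappa\ell}{w^2}\Big(\frac Hm+w\bar e\Big)\le4\kappa\Big(\frac{\ell^2}{w^2}H+\frac\ell w\,c\bar e\Big)\le\frac{4\kappa}k\,C(\pi).$$

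Here we bounded the minimum by $m\ell$ in the first term and by $c$ in the second. By Theorem 3.3(ii), the policy $\mathcal T_P\pi$ costs at most $\kappa C(\pi)$ in each period. The finitely many early blocks have finite cost, and the theorem follows. $\square$

## B Proofs of the Results in Section 4

Write $R_t$, $X_t$ and $N_t$ for the sums of $q_s$, $e_s$ and $D_s$ over $1\le s\le t$, with value zero for $t\le0$. Then $y_t=y_0+R_t+X_t-N_t$.

### B.1 Technical Lemmas

The first lemma uses the common-threshold rounding familiar from discrete convex analysis (Murota 2003).

**Lemma B.1 (rounding).** *Given a policy, add to its seed an independent $U$ that is uniform on $[0,1)$. Define*

$$\hat R_t=\lfloor R_t+U\rfloor,\qquad\hat y_t=\hat R_t+\lceil y_0+X_t-U\rceil-N_t,$$

*and let $\hat q_t$ and $\hat e_t$ be the increments of $\hat R_t$ and of the ceiling term. This is an integer-valued policy with the same expected cost in each period. It satisfies $|\hat y_t-y_t|\le1$ and $\hat q_t\le q_t+1$, and it preserves an empty start.*

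*For an $\ell$-block policy, the rounded schedule of block $j$ is $\mathcal F_{j\ell+1-L}$-measurable and satisfies (5) with $r=r_j$.*

*Proof.* Floors and ceilings are monotone, so the rounded orders are nonnegative. The measurability requirements, the bound on $\hat q_t$ and the claim about an empty start are immediate.

For real $\gamma$ and $\gamma'$, averaging over $U$ gives $\mathbb E\lfloor\gamma+U\rfloor=\gamma$ and $\mathbb E\lceil\gamma'-U\rceil=\gamma'$. Also,

$$\lfloor\gamma+U\rfloor+\lceil\gamma'-U\rceil=\lfloor\gamma+U\rfloor-\lfloor-\gamma'+U\rfloor\in\big\{\lfloor\gamma+\gamma'\rfloor,\lceil\gamma+\gamma'\rceil\big\}.$$

Thus, given the original process, $\hat e_t$ has mean $e_t$, and $\hat y_t$ has mean $y_t$ and lies in $\{\lfloor y_t\rfloor,\lceil y_t\rceil\}$. Since $G$ is affine between these integers, the expected cost is unchanged.

For a block policy, $R_{j\ell+i}=A_j+r_ji$ for $1\le i<\ell$, where $A_j$ does not depend on $i$. This gives (5), with $\alpha$ the fractional part of $A_j+U$. $\square$

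**Lemma B.2 (truncation).** *Let $k\ge5$ and $Y=6k(L_0+L)M$. For every integer-valued policy $\pi$ with an empty start and finite cost, there is a $(1,Y)$-confined policy of cost at most $(1+1/k)C(\pi)$.*

*Proof.* We modify the policy twice. Both modifications preserve integrality, and the cost comparisons hold pathwise for every horizon $n$.

*Step 1: a lower bound on $y$.* We arrange that $y_t\ge-Y_1$, where $Y_1=(k+2)LM$. If $b=\infty$, finite cost already implies $y_t\ge0$.

Suppose $c\ge bL$. Replace each express order by a regular order placed in the same period. Each unit is delayed by $L$ periods, which costs at most $bL\le c$. Next replace $R_t$ by $\max(R_t,N_{t-L})$. This changes $y_t$ only by raising it to a value in $[-LM,0]$. The cost does not increase, and now $y_t\ge-LM$.

Suppose instead that $c<bL<\infty$. Put $K=(kL+1)M$ and

$$Z_t=R_t+X_t,\qquad Z^*_t=\max(Z_t,\,N_{t-L}-K),\qquad y^*_t=Z^*_t-N_t.$$

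Then $y^*_t\ge-K-LM\ge-Y_1$. Moreover $G(y^*_t)\le G(y_t)$, because $y_t^*\ne y_t$ implies $y_t<y_t^*\le0$. To realize $y^*$, define

$$f_t=\min\big(q_t,\,(N_{t-L}-K-R_{t-1}-X_{t-L})^+\big),\qquad q^*_t=q_t-f_t,\qquad e^*_t=Z^*_t-Z^*_{t-1}-q^*_t.$$

The delivery $q_t^*$ is $\mathcal F_{t-L}$-measurable. If $q^*_t=0$, then $e_t^*\ge0$ because $Z^*$ is nondecreasing. Otherwise $f_t$ equals the second argument of the minimum, so $Z^*_{t-1}\le Z_{t-1}+f_t$. Together with $Z^*_t\ge Z_{t-1}+q_t$, this again gives $e_t^*\ge0$.

It remains to bound the extra express volume. Let $\delta_t=(N_t-K-R_{t+L}-X_t)^+$, so that $\delta_0=0$ and $Z_n^*-Z_n\le\delta_{n-L}$. Then

$$\delta_t+f_{t+L}=(N_t-K-R_{t+L-1}-X_t)^+\le\delta_{t-1}+M\,\mathbf 1\{y_{t-1}<M-K\}.$$

The inequality uses $D_t\le M$ and $y_{t-1}\le R_{t-1+L}+X_{t-1}-N_{t-1}$. Summing over $1\le t\le n-L$,

$$\sum_{t\le n}(e^*_t-e_t)=\sum_{t\le n}f_t+Z_n^*-Z_n\le M\cdot\#\{1\le t\le n:\ y_t<-kLM\}.$$

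In each period counted on the right, $G(y_t)\ge bkLM\ge ckM$. The extra express cost is therefore at most $k^{-1}\sum_{t\le n}G(y_t)$.

*Step 2: an upper bound on $y$.* Let $(q,e,y)$ now denote the policy from Step 1, and put $A=S^*+LM$. We postpone orders that cannot yet be needed. Starting empty, define in each period $t$

$$e^\dagger_t=\min\Big(X_t-X^\dagger_{t-1},\ \big(S^*-y^\dagger_{t-1}-q^\dagger_t+D_t\big)^+\Big),$$

$$q^\dagger_{t+L}=\min\Big(R_{t+L}-R^\dagger_{t+L-1},\ \Big(A-y^\dagger_t-\sum_{s=t+1}^{t+L-1}q^\dagger_s\Big)^+\Big).$$

Then $X^\dagger\le X$, $R^\dagger\le R$ and $y^\dagger\le y$. Write $Q_t=\sum_{s=t+1}^{t+L}q^\dagger_s$.

If $X^\dagger_t<X_t$, then $y^\dagger_t\ge S^*$. If $R^\dagger_t<R_t$, then $y^\dagger_{t-L}+Q_{t-L}\ge A$, so again $y^\dagger_t\ge A-LM=S^*$. Hence in every period either $y^\dagger_t=y_t$ or $S^*\le y_t^\dagger<y_t$. The cost does not increase, and $y^\dagger_t\ge-Y_1$.

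If $q^\dagger_{t+L}>0$, then $y_t^\dagger+Q_t\le A$, so $Q_t\le A+Y_1$. Otherwise $Q_t\le Q_{t-1}$. Thus $Q_t\le A+Y_1$ always.

Next consider $y_t^\dagger+Q_t$. It is at most $S^*+A+Y_1$ if $e_t^\dagger>0$, and at most $A$ if $q^\dagger_{t+L}>0$. In all other periods it does not increase. Therefore

$$|y^\dagger_t|\le S^*+A+Y_1\le Y/3.$$

Finally, (1) gives $q^\dagger_t\le2Y/3+M\le Y$. So the policy is $(1,Y)$-confined. $\square$

**Lemma B.3.** *The catalogue $\mathcal P(\ell,B)$ can be listed in time polynomial in $\ell$ and $B$.*

*Proof.* In the $(\alpha,r)$-plane, draw the lines $\alpha+ri=z$ for $1\le i\le\ell$ and $z\in\{0,\dots,\ell B+1\}$, together with the sides of $[0,1]\times[0,B]$. These $O(\ell^2B)$ lines form an arrangement with $O(\ell^4B^2)$ vertices, edges and cells, which can be listed in polynomial time. Within the rectangle, all floors in (5) are constant on each such face. Evaluate them at one point of each face with $\alpha<1$, and combine the result with all choices of $p_1$ and $p_\ell$. $\square$

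### B.2 Proof of Proposition 4.2

Let $(\rho,V)$ be any subsolution. Under a confined policy, $D_{t+1}$ is independent of $\mathcal F_t$. So for all large $t$, inequality (6) gives

$$\mathbb E\,g(x_t,a_t)\ge\rho+\mathbb EV(x_t)-\mathbb EV(x_{t+1}).$$

Since $V$ is bounded, averaging over $t$ shows that the policy costs at least $\rho$.

The program (6) is feasible, with $\rho=0$ and $V=0$, and we have just shown that it is bounded. Linear programming duality now gives optimal solutions $(\rho,V)$ and $\lambda$ with equal values. This also proves (i).

(ii) Step 2a ends in finite expected time because $\mu>0$. Step 2b is feasible, since the deliveries after $t_0$ are ordered no earlier than $t_0+1-L$ and the level chosen by $a^\circ$ is at least $\underline y$. Thus $t_0$ is a stopping time with finite mean, and the state in period $t_0+1$ has law $\mathbb P(\cdot\mid x^\circ,a^\circ)$.

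By (7), every possible successor of a pair with $\lambda>0$ has an action with $\lambda>0$. Hence Step 2c is always defined. By complementary slackness, (6) is an equality for each such pair. The one-period costs are bounded, so telescoping shows that the average expected cost converges to $\rho$.

(iii) Use the seed to draw $(x_0,a_0)$ from $\lambda$. This determines $y_0$ and $q_1,\dots,q_L$. Afterwards, in state $x$ choose action $a$ with probability proportional to $\lambda(x,a)$. By (7), the pair $(x_t,a_t)$ has law $\lambda$ for every $t$. The resulting policy is steady, obeys the stated bounds, and costs $\rho(1,B)$. $\square$

### B.3 Proof of Theorem 4.3 and Corollary 4.4

*Proof of Theorem 4.3.* A policy that uses only the express supplier shows that $\mathrm{OPT}<\infty$. Lemma B.2 and Proposition 4.2(i) give

$$\rho(1,Y)\le(1+1/k)\,\mathrm{OPT}.$$

If $\ell=1$, every $(1,Y)$-confined policy is $(1,B)$-confined, so the same bound holds for $\rho(\ell,B)$.

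Suppose $\ell>1$, so that $L\ge k^2$. Proposition 4.2(iii) provides a steady policy $\pi$ of cost $\rho(1,Y)$ with $|y_t|\le Y$ and $q_t\le Y$. This policy is used only in the analysis.

Apply the construction of Theorem 3.5 to $\pi$. Since $\kappa\le2$ and $\bar s\le Y/3$, formula (4) gives $q'_t\le Y$ and $|y'_t|\le3Y$. Consequently

$$r_j\le Y,\qquad q''_t\le\ell Y,\qquad|y''_t|\le4\ell Y.$$

By Lemma B.1, rounding $\pi''$ gives an $(\ell,B)$-confined policy of the same cost. Proposition 4.2(i) and Theorem 3.5 now yield

$$\rho(\ell,B)\le\Big(1+\frac1k\Big)\Big(1+\frac2k\Big)\Big(1+\frac4k\Big)\mathrm{OPT}\le e^{\varepsilon/2}\,\mathrm{OPT}\le(1+\varepsilon)\,\mathrm{OPT}.$$

In both cases, Proposition 4.2(ii) shows that the output policy costs $\rho(\ell,B)$. In particular, $\mathrm{OPT}\le\rho(\ell,B)$.

For the running time, note that $L/\ell\le2k^2$, so a state contains at most $2k^2+1$ schedules. By Lemma B.3, the model has $(\ell B)^{O(k^2)}$ states and feasible pairs. The law of $S$, and hence each value of $G$, is computed by convolution and has bit length polynomial in $\beta$, $L_0$ and $\log B$. Linear programs with rational data are solvable in polynomial time (Khachiyan 1979). Since $\ell B$ is polynomial in $k(L_0+L)M$, the stated bound follows. $\square$

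*Proof of Corollary 4.4.* The first inequality holds because every policy for $L+j$ is a policy for $L$.

For the second, fix $k\ge5$. As above, take a steady policy $\pi$ for $L$ of cost at most $(1+1/k)\mathrm{OPT}(L)$, and let $P\equiv j$. By Theorem 3.3, $\mathcal T_P\pi$ is a bounded policy for $L+j$ of cost at most $(1+j/L)C(\pi)$. After rounding, it is $(1,B)$-confined for some $B$. Parts (i) and (ii) of Proposition 4.2, applied with $L+j$, give

$$\mathrm{OPT}(L+j)\le(1+j/L)(1+1/k)\,\mathrm{OPT}(L).$$

Let $k\to\infty$. $\square$
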